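\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\EMPH}[1]{\textbf{\emph{#1}}}
\newcommand{\Lift}[1]{\widehat{#1}}
\DeclareMathOperator{\Pre}{Pre}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Shortest Homotopic Walks in Arbitrary Directed Graphs on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose a directed graph with non-negative edge weights is drawn on an orientable surface, with arbitrary crossings. We describe deterministic polynomial-time algorithms that find a shortest contractible closed walk, a shortest walk homotopic to a given path, or a shortest closed walk freely homotopic to a given curve, or report that no such walk exists. The surface is part of the input. Optimal walks can have exponentially many edges, so we return them in compressed form. The algorithm of Erickson and Wang for contractible walks requires the graph to be embedded.

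In algebraic terms, our result places the rational subset and submonoid membership problems for surface groups in P, even in their optimization versions. For genus at least $2$, both membership problems are P-complete. This gives a polynomial-time answer to a decidability question of Foniqi, Gray, and Nyberg-Brodda. We also show that inclusion of rational subsets of these groups is PSPACE-complete.

All these results follow from one structure theorem. In a weighted directed graph that is periodic under a hyperbolic surface group, a shortest walk stays within polynomial distance of every point of the geodesic between its endpoints, and passes that point through one of polynomially many explicit checkpoints, which do not depend on the weights.
\end{abstract}

\section{Introduction}

Finding a shortest curve with prescribed topology is one of the basic problems of computational topology. For undirected graphs embedded on a surface, Colin de Verdi\`ere and Erickson \cite{ce} compute shortest paths and closed walks in a given homotopy class in polynomial time. For embedded directed graphs, there are efficient algorithms for shortest non-contractible and non-separating cycles \cite{ccl,fox}, and Erickson and Wang \cite{ew} compute a shortest contractible closed walk in $O(g^6m^9)$ time, where $g\ge2$ is the genus and $m$ is the number of edges. Their algorithm has two ingredients. A theorem of Hass and Scott \cite{hs} implies that some optimal walk has at most $m$ edges, and a context-free grammar of polynomial size generates all contractible walks that short.

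The first ingredient fails when edges may cross. Let $x_1,\dots,x_k$ freely generate a subgroup of the fundamental group, and draw a one-vertex graph whose $k+1$ loops represent
\[
x_1,\quad x_1^{-1}x_2^2,\quad x_2^{-1}x_3^2,\quad\dots,\quad x_{k-1}^{-1}x_k^2,\quad x_k^{-1}.
\]
Starting from the first loop, we can cancel each remaining letter by inserting a loop after it, so this graph has a contractible closed walk. Exponent sums show that every such walk uses the last loop at least $2^{k-1}$ times. In general there is no evident bound on either the length of an optimal walk or the distance it travels in the universal cover.

The same difficulty is well known in group theory. A directed graph drawn on a surface is a finite automaton whose transitions are labeled by elements of the fundamental group. The elements it accepts form a \emph{rational subset}, and asking for a walk in a given homotopy class is the \emph{rational subset membership problem} \cite{lohrey}. One-vertex graphs give the \emph{submonoid membership problem}. Both problems are solvable in polynomial time for free groups, by the method of Benois \cite{benois}, and undecidable for some hyperbolic groups \cite{rips}. Myasnikov, Nikolaev, and Ushakov \cite{mnu} handle acyclic automata over any hyperbolic group in polynomial time. Foniqi, Gray, and Nyberg-Brodda \cite[Question 3.11]{fgn} asked whether the two problems are decidable for closed surfaces. The closest published results that we know of decide membership in special families of submonoids. These are due to Foniqi and Gray \cite{fg} and to Asencio-Mart\'in, Britnell, Duncan, Francoeur, and Rees \cite{abdfr}.

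\medskip
We solve the general problem, with weights, in polynomial time. Table \ref{T:results} lists our results. The exponents in our running times are absolute constants, but they are large, and we make no attempt to optimize them. In particular, we claim no speedup in the embedded cases mentioned above.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
\textbf{Problem} & \textbf{Earlier work} & \textbf{This paper}\\\hline
Shortest contractible closed walk & embedded graphs \cite{ew} & polynomial\\
Shortest (freely) homotopic walk & embedded undirected graphs \cite{ce} & polynomial\\\hline
Submonoid membership & special submonoids \cite{fg,abdfr} & P-complete\\
Rational subset membership & acyclic automata \cite{mnu} & P-complete\\
Rational subset inclusion & & PSPACE-complete
\end{tabular}
\caption{Results for closed orientable surfaces of genus at least $2$.}
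\label{T:results}
\end{table}

In Section \ref{S:guards}, we define what it means for a finite set of group elements to \emph{guard} a walk. Roughly, the walk must visit a translate of that set at every point of the geodesic between its endpoints. Guarded walks have parse trees with few types of nodes. This step follows the triangulation method of Muller and Schupp \cite{ms}, as adapted by Erickson and Wang. Guarding is a quantitative relative of the fellow-traveling hypothesis in \cite{abdfr}. The important difference is that our guards are not balls. They have polynomial radius, but also polynomial cardinality.

Section \ref{S:trapped} contains the main geometric argument. We show that if a strongly connected graph cannot cheaply make progress toward some point at infinity, then all its cheap walks have a small guard. The idea of separating semigroups that move freely in the hyperbolic plane from those with a forbidden region was suggested by work of Jacques and Short \cite{js}, although we use none of their results. Our proof places a forbidden horoball near each vertex and joins neighboring horoballs into walls. If one long ray escapes all the walls, we use the pigeonhole principle to construct an escaping ray about twice as long, which cannot go on forever.

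In Section \ref{S:shortest}, we treat the remaining subgraphs, which can move cheaply in every direction. They provide shortcuts, so shortest walks cannot stray far from geodesics in this case either. The result is the structure theorem, Theorem \ref{Th:structure}. Finally, we derive our algorithms in Section \ref{S:algo}.

\section{Background}

\subsubsection*{The Surface Group}

Until Section \ref{S:algo} we work with the single group
\[
\Gamma=\langle a_1,b_1,a_2,b_2\mid [a_1,b_1][a_2,b_2]\rangle .
\]
All constants hidden by $O(\cdot)$, $\Omega(\cdot)$, and $\asymp$ (equality up to a constant factor) are absolute.

We write $|\gamma|$ for the word length of $\gamma\in\Gamma$, and $B(r)$ for the set of elements of length at most $r$. Thus $B(r)$ has $2^{O(r)}$ elements. A \EMPH{Cayley geodesic} is a shortest path in the Cayley graph. Let $\Pre(\gamma)$ be the set of elements represented by prefixes of the lexicographically first shortest word for $\gamma$, and let $\Pre(Z)=\bigcup_{\gamma\in Z}\Pre(\gamma)$. These normal forms can be computed in polynomial time, and the set of all geodesic words is a regular language \cite{wp}. A set $Z\subset\Gamma$ has \EMPH{complexity} at most $r$ if it has at most $r$ elements and lies in $B(r)$.

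The subgroups $F_1=\langle a_1,a_2\rangle$ and $F_2=\langle b_1,b_2\rangle$ are free of rank $2$. Killing the generators of either one retracts $\Gamma$ onto the other, so both are undistorted.

\subsubsection*{Hyperbolic Geometry}

Fix a free, discrete, cocompact action of $\Gamma$ on the hyperbolic plane by orientation-preserving isometries, and fix a base point $o$. We identify $\gamma$ with the point $\gamma o$, and write $\dist$ for hyperbolic distance. We use the following standard facts \cite{bh,katok}.

\begin{itemize}
\item[(H1)] Word distance and hyperbolic distance agree up to a constant factor. Quasi-geodesics with fixed constants, including Cayley geodesics, are at Hausdorff distance $O(1)$ from the hyperbolic geodesics with the same endpoints. In either metric, each side of a geodesic triangle lies within a constant $\delta$ of the other two sides, and each side of a geodesic $k$-gon lies within $O(\log k)$ of the other sides.
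\item[(H2)] If two points $p,q$, possibly ideal, subtend an angle $\alpha$ at $z$, then the distance from $z$ to the geodesic $[p,q]$ is $\min\{\dist(z,p),\dist(z,q),\ln(1/\alpha)\}\pm O(1)$. Moving $z$ by distance $r$ changes the angle between two ideal points by a factor of at most $e^{r}$.
\item[(H3)] Every $\gamma\ne1$ translates along an axis by distance $\Omega(1)$, so its trace has absolute value $2+\Omega(1)$. For every point $z$, some fundamental segment of this axis lies within $O(1)$ of $[z,\gamma z]$. Commuting nontrivial elements have the same axis.
\item[(H4)] Every $\Gamma$-orbit in the ideal circle is dense, and the pairs of endpoints of axes are dense among all pairs of ideal points.
\end{itemize}

For an ideal point $\xi$, let $f_\xi$ be a \EMPH{Busemann function}, with its sign chosen to increase toward $\xi$. This function is $1$-Lipschitz, and its superlevel sets are the \EMPH{horoballs} centered at $\xi$. In the upper half-plane model, up to additive constants,
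\[
f_\infty(x,y)=\ln y\qquad\text{and}\qquad f_\xi(x,y)=\ln\frac{y}{(x-\xi)^2+y^2}.
\]
We call $y$ the \EMPH{height} of the point $(x,y)$. For each of the groups $F=F_1,F_2$, we write $a,b$ for its two generators, and we fix \EMPH{$F$-coordinates}: an upper half-plane model in which $a$ acts as $z\mapsto\lambda z$ for some $\lambda>1$.

\subsubsection*{Labeled Graphs and Their Lifts}

A \EMPH{labeled graph} $G$ is a finite directed graph in which every edge has a label in $B(1)$ and a weight. We call its $n\ge2$ vertices \EMPH{states}. Among edges with the same tail, head, and label we keep only the lightest, so the number of edges is $m=O(n^2)$. \emph{Until Section \ref{S:algo}, all weights are positive.} Thus only finitely many walks in $G$ have weight below any given bound. The label of a walk is the product of its edge labels.

The \EMPH{lift} $\Lift G$ has a vertex $(\gamma,q)$ for every $\gamma\in\Gamma$ and every state $q$. An edge of $G$ from $p$ to $q$ with label $s$ lifts to edges of the same weight from $(\gamma,p)$ to $(\gamma s,q)$. The group acts on $\Lift G$ by left multiplication. We draw $(\gamma,q)$ at its \EMPH{position} $\gamma$, and we draw edges as geodesic segments. A walk \EMPH{meets} a set $Y\subset\Gamma$ if one of its vertices has position in $Y$. The \EMPH{diameter} of a walk is the largest word distance between two of its positions. A \EMPH{shortest} walk is one of minimum weight between its endpoints, and $d(u,v)$ denotes this minimum weight. The word \emph{distance} always refers to positions, never to weights.

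\section{Guards and Grammars}\label{S:guards}

Let $Z\subset\Gamma$ be a finite set containing $1$. We say that $Z$ \EMPH{guards} a walk $\omega$ in $\Lift G$ if every subwalk $\omega'$ of $\omega$ meets $\gamma Z$, for every $\gamma$ on every Cayley geodesic between the endpoints of $\omega'$. In that case, if $\gamma$ is merely within distance $r$ of a Cayley or hyperbolic geodesic between those endpoints, then $\omega'$ meets $\gamma B(O(r+1))Z$. Every such set $Z$ guards every single edge. The following lemma is immediate from (H1).

\begin{lemma}\label{L:concat}
If $Z$ guards each of $k\ge2$ walks, then $B(O(\log k))Z$ guards their concatenation.
\end{lemma}

\subsection{Parsing Guarded Walks}

Define $Z'=B(\delta)\,\Pre(B(\delta)Z)^{-1}B(\delta)Z$. The complexity of $Z'$ is polynomial in that of $Z$.

\begin{lemma}\label{L:track}
Suppose $Z$ guards $\omega$, and let $\gamma_0,\dots,\gamma_d$ be a Cayley geodesic between its endpoints. There are times $t_0\le\dots\le t_d$ such that the position $\omega(t_i)$ lies in $\gamma_iZ'$ for all $i$.
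\end{lemma}

\begin{proof}
We choose the times in reverse order. We maintain the invariant that $\omega(t_i)=\gamma_j\zeta$ for some $j\ge i$ and $\zeta\in B(\delta)Z$, where $\gamma_i$ is within $\delta$ of $\gamma_j\Pre(\zeta)$. This implies $\omega(t_i)\in\gamma_iZ'$. Initially $t_d$ is the last time, $j=d$, and $\zeta=1$.

Consider a triangle with corners $\gamma_0$, $\gamma_j$, and $\gamma_j\zeta$. If $\gamma_{i-1}$ is within $\delta$ of the side $\gamma_j\Pre(\zeta)$, let $t_{i-1}=t_i$. Otherwise $\gamma_{i-1}$ is within $\delta$ of a geodesic from $\gamma_0$ to $\omega(t_i)$. Then $\omega$ meets $\gamma_{i-1}B(\delta)Z$ at some time $t_{i-1}\le t_i$, and we reset $j$ to $i-1$.
\end{proof}

For a set $\Sigma\subset\Gamma$, a \EMPH{$\Sigma$-parse} of a nonempty walk is a recursive splitting of the walk into two nonempty subwalks, down to single edges, in which every subwalk that occurs has its label in $\Sigma$.

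\begin{lemma}\label{L:parse}
Given $Z$ and $\eta\in\Gamma$, we can compute in polynomial time a set $\Sigma$ such that every nonempty walk with label $\eta$ that is guarded by $Z$ has a $\Sigma$-parse.
\end{lemma}

\begin{proof}
Let $\Sigma_0=\{\eta\}\cup (Z')^{-1}B(1)Z'$ and $\Sigma=\Sigma_0\cup B(1)\Pre(B(1)\Sigma_0)Z'$. We show by induction on the number of edges that every nonempty walk guarded by $Z$ with label in $\Sigma_0$ has a $\Sigma$-parse.

Suppose the walk has at least two edges. Cut off its first edge. The remainder has label in $B(1)\Sigma_0$. Cut the remainder at the times given by Lemma \ref{L:track} for the normal form of that label, and discard empty pieces. Every piece has fewer edges than the original walk and has its label in $\Sigma_0$, so it has a $\Sigma$-parse. Every concatenation of an initial sequence of pieces has its label in $\Sigma$. Thus we can combine the parses from left to right.
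\end{proof}

\begin{corollary}\label{C:diam}
Let $\omega$ be a shortest walk in the lift of any subgraph of $G$. If $\omega$ has label $\eta$ and a guard of complexity $r$, then its diameter is $(n+r+|\eta|)^{O(1)}$.
\end{corollary}

\begin{proof}
No two nested subwalks in a $\Sigma$-parse have the same first state, label, and last state. Otherwise we could replace the outer one with a translate of the inner one and save weight. The parse therefore has depth at most $n^2|\Sigma|$. Each level moves the endpoints of a subwalk by at most the length of an element of $\Sigma$.
\end{proof}

\subsection{A Universal Guard}

The guards we construct in Section \ref{S:trapped} are not explicit. That will not matter, because a bound on the diameter yields an explicit guard.

\begin{lemma}\label{L:box}
Fix $F$-coordinates. There is a finite set $T\subset\Gamma$ with the following property, for all sufficiently large $r$. Suppose a Cayley geodesic between the endpoints of a walk $\omega$ passes through $1$, but $\omega$ stays at hyperbolic distance at least $r$ from $o$. Then for some $g\in T$, the translate $g\omega$ has a subwalk inside the box $[-2,2]\times(0,O(e^{-r})]$ with one endpoint left of $x=-1$ and the other right of $x=1$.
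\end{lemma}

\begin{proof}
By (H2), the endpoints subtend an angle $\Omega(1)$ at $o$, so the radial projection of $\omega$ from $o$ sweeps an ideal arc of angle $\Omega(1)$. By (H4), every open arc contains the image of the ideal interval $[-2,2]$ under some element of $\Gamma$. Finitely many elements suffice for all arcs of angle $\Omega(1)$, and we let $T$ consist of their inverses.

Thus for some $g\in T$, the radial projection of $g\omega$ from $go$ crosses $[-2,2]$. Take a portion whose projection crosses $[-3/2,3/2]$ without leaving it. Every point of this portion is within Euclidean distance $O(e^{-r})$ of its projection. Its edges have Euclidean length $O(e^{-r})$, so we can round its ends to vertices.
\end{proof}

For $R\ge1$ and a sufficiently large constant $C$, define
\[
U_R=B(C)\,\{a_1^{-i}\mid 0\le i\le CR\}\,B(C).
\]
This set has complexity $O(R)$.

\begin{lemma}\label{L:universal}
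$U_R$ guards every walk of diameter at most $R$.
\end{lemma}

\begin{proof}
After passing to a subwalk and translating, we must show that a walk $\omega$ whose geodesic passes through $1$ meets $U_R$. This is clear if $\omega$ comes within a constant distance of $o$. Otherwise, by Lemma \ref{L:box} in $F_1$-coordinates, some $g\omega$ with $g\in T$ crosses the line $x=0$ below height $1$. This line is the axis of $a_1$, and the crossing is at distance $O(R)$ from $o$.
\end{proof}

Lemmas \ref{L:parse} and \ref{L:universal} give a context-free grammar of size $R^{O(1)}$, with nonterminals $\Sigma$, that generates only trivial words and generates every nonempty trivial word of \emph{diameter} at most $R$. The grammar of Erickson and Wang is designed for words of bounded \emph{length}. It remains to bound the diameter of shortest walks.

\section{Trapped Walks}\label{S:trapped}

Throughout this section, $H$ is a strongly connected subgraph of $G$, and $\wt(H)$ is the sum of its edge weights. All walks lie in $\Lift H$.

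A walk from $u$ to $v$ \EMPH{advances} toward an ideal point $\xi$ if $f_\xi(v)>f_\xi(u)+1$. Let $\mu(q,\xi)$ be the minimum weight of a walk from $(1,q)$ that advances toward $\xi$, or $\infty$ if there is none. Define
\[
\mu(H)=\max_{q,\xi}\mu(q,\xi).
\]
This maximum is attained. Indeed, advancing is an open condition on $\xi$. So if every $\mu(q,\xi)$ is finite, then these numbers are bounded by compactness, and they take only finitely many values.

We call $\mu(H)-4\wt(H)$ the \EMPH{budget}, and we assume that it is positive (possibly infinite). Our goal is a small guard for all walks whose weight is well below the budget.

\subsection{Posts and Walls}

We first find two directions in which a walk from a given vertex cannot travel far.

\begin{lemma}\label{L:two}
There is an ideal point $\xi^*$, and for each state $q$ there are elements $\phi_q,\phi'_q\in B(O(n))$, with the following properties. The points $\phi_q\xi^*$ and $\phi'_q\xi^*$ subtend an angle at least $e^{-O(n)}$ at $o$. Every walk from $(1,q)$ whose weight is less than the budget increases the Busemann function of each of these points by at most $O(n)$.
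\end{lemma}

\begin{proof}
Let $(q^*,\xi^*)$ attain $\mu(H)$. For each state $q$, fix simple paths $P_q$ from $q^*$ to $q$ and $P'_q$ from $q$ to $q^*$ in $H$. A \emph{short loop} is the label of a closed walk $P_qP'_q$, or of a closed walk $P_p\,e\,P'_q$ where $e$ is an edge from $p$ to $q$. These walks have at most $2n$ edges and weight at most $3\wt(H)$. The subgroup $\Pi$ generated by the short loops contains the label of every closed walk at $q^*$. Fix $q$, and let $\alpha$ be the label of $P_q$.

First suppose that two short loops do not commute. Use a half-plane model in which $o=(0,1)$ and $\xi^*=\infty$. The two loops are matrices in $\mathrm{SL}_2(\mathbb R)$ with entries of size at most $e^{O(n)}$. If both their inverses move $\xi^*$ by an angle at most $\varepsilon$, then their lower left entries have size at most $\varepsilon e^{O(n)}$. The trace of their commutator is then within $\varepsilon e^{O(n)}$ of $2$. So by (H3), there is a short loop $s$ whose inverse moves $\xi^*$ by an angle at least $e^{-O(n)}$.

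Let $\phi_q=\alpha^{-1}$ and $\phi'_q=\alpha^{-1}s^{-1}$. For either of these elements $\phi$, there is a walk of weight at most $4\wt(H)$ from $(\phi,q^*)$ to $(1,q)$. No walk from $(\phi,q^*)$ of weight less than $\mu(H)$ advances toward $\phi\xi^*$. Because $|\phi|=O(n)$, the lemma follows in this case.

Now suppose that $\Pi$ is abelian. By (H3), it preserves a line within distance $O(n)$ of $o$. Every vertex reachable from $(1,q)$ has its position in $\alpha^{-1}\Pi B(n)$. This set lies within $O(n)$ of a line, and hence within $O(n)$ of two rays from $o$. By (H4) and compactness, there are $\phi_q,\phi'_q\in B(O(1))$ such that the directions of $\phi_q\xi^*$ and $\phi'_q\xi^*$ make angles at least $\pi/10$ with each other and with both rays. Their Busemann functions increase by at most $O(1)$ along the two rays.
\end{proof}

Let $\sigma$ be the unit-speed ray from $o$ to $\xi^*$. Let $D$ be a sufficiently large constant multiple of $n$, let $D_0$ be a sufficiently large constant, and let $p^*=\sigma(D+D_0)$. Each vertex $(\gamma,q)$ owns two \EMPH{posts}, namely the pairs $(gp^*,g\xi^*)$ for $g=\gamma\phi_q$ and $g=\gamma\phi'_q$. A post $(p,\xi)$ has a \EMPH{base} $p$, a \EMPH{foot} $\xi$, and a horoball $\{z\mid f_\xi(z)>f_\xi(p)\}$. The assignment of posts commutes with the action of $\Gamma$. Every base is within $O(n)$ of its owner, and Lemma \ref{L:two} implies:
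\begin{equation}\label{E:avoid}
\text{\emph{No walk from $v$ of weight below the budget ends in the horoball of a post of $v$.}}
\end{equation}

Let $F$ be $F_1$ or $F_2$, use $F$-coordinates, and let $\Lambda=F\infty$ be the orbit of $\infty$. A post $(p,\xi)$ is \EMPH{exterior} if $\xi$ makes an angle at least $\pi/2$ at $p$ with every point of $\Lambda$. This property is invariant under $F$.

\begin{lemma}\label{L:exterior}
For at least one choice of $F$, every vertex owns an exterior post.
\end{lemma}

\begin{proof}
Say that $F$ \emph{carries} a segment if the segment lies within a constant $C_0$, specified below, of a left coset of $F$. Suppose both $F_1$ and $F_2$ carry a segment. Comparing its endpoints in the two cosets gives an equation $w_1=xw_2x'$, where $w_i\in F_i$, the elements $x,x'$ have bounded length, and $\dist(o,w_1o)$ is the length of the segment up to $O(1)$. Retracting onto $F_1$ shows that $w_1$ has bounded length. So if $D_0$ is large, we can choose $F$ that does not carry $\sigma[D,D+D_0]$.

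Consider any vertex. By Lemma \ref{L:two} and (H2), it has a post $(gp^*,g\xi^*)$ such that $g\xi^*$ and $\infty$ subtend an angle at least $e^{-O(n)}$ at $go$. The half-plane beyond the perpendicular to $g\sigma$ at $g\sigma(D)$ subtends an angle $O(e^{-D})$ at $go$, so its ideal boundary does not contain $\infty$.

If this post is not exterior, then some $\theta\in\Lambda$ lies beyond the perpendicular at $g\sigma(D+D_0)$. The line from $\infty$ to $\theta$ crosses both perpendiculars, so it passes within an absolute constant of every point of $g\sigma[D,D+D_0]$. By (H1), this line lies within $O(1)$ of $F$. For a suitable $C_0$, independent of $D_0$, we conclude that $F$ carries $\sigma[D,D+D_0]$, a contradiction.
\end{proof}

We fix this choice of $F=\langle a,b\rangle$ and work in $F$-coordinates. Consider an exterior post with base $(x,y)$ and foot $\xi$. Visual angle from $(x,y)$ has density at most $2/y$ on the real line. Applying the definition to $\infty$ and to the other points of $\Lambda$ gives
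\begin{equation}\label{E:post}
|x-\xi|\le y\le 2|\xi-\theta|\qquad\text{for all }\theta\in\Lambda\setminus\{\infty\}.
\end{equation}

A \EMPH{wall} is a pair of exterior posts with distinct feet, one owned by each endpoint of an edge of $\Lift H$. Its \EMPH{interval} $I$ is the closed real interval between the feet, and $|I|$ denotes the Euclidean length of $I$. The group $F$ maps walls to walls. The two bases of a wall are within $O(n)$ of each other. Hence there is a number $L=e^{O(n)}\ge1$ such that for either post of any wall, with height $y$ and foot $\xi$,
\begin{equation}\label{E:wall}
|I|\le Ly/2\le L|\xi-\theta|\qquad\text{for all }\theta\in\Lambda\setminus\{\infty\}.
\end{equation}

\subsection{Sealed Intervals}

A \EMPH{crossing} is a walk $v_0,\dots,v_N$, together with an exterior post $(p_t,\xi_t)$ of each $v_t$, such that $\xi_0<-1/2$, $\xi_N>1/2$, and $|\xi_t-\xi_{t-1}|\le1/4$ for all $t$. Fix a crossing, and let $c$ be its weight. For $|\theta|\le1/2$, define
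\[
\tau(\theta)=1+\max\{t\mid\xi_t\le\theta\}.
\]
The function $\tau$ is non-decreasing. The \EMPH{anchor} of an interval $I\subseteq[-1/2,1/2]$ is the vertex $v(I)=v_{\tau(\max I)}$. Thus anchors occur along the crossing in the order of the right endpoints of their intervals.

A \EMPH{level} is an integer $\ell\ge0$ such that $(2\ell+1)c$ is less than the budget. An interval $I\subseteq[-1/2,1/2]$ is \EMPH{$\ell$-sealed} if it is the interval of a wall, and no walk from $v(I)$ of weight at most $2\ell c$ ends in either horoball of that wall. The edge that defines the wall need not belong to the crossing. Every $(\ell+1)$-sealed interval is $\ell$-sealed.

Let $\theta\in\Lambda$ with $|\theta|\le1/4$, and let $t=\tau(\theta)$. The interval $[\xi_{t-1},\xi_t]$ contains $\theta$, and its anchor occurs at time $t$ or later. By \eqref{E:avoid}, it is sealed at every level. Let $s_\ell(\theta)$ be the length of a longest $\ell$-sealed interval containing $\theta$. A longest one exists, because \eqref{E:post} and \eqref{E:wall} confine the bases of all longer competitors to a compact set. By \eqref{E:post},
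\begin{equation}\label{E:lower}
s_\ell(\theta)\ge\tfrac12\min_t\operatorname{height}(p_t).
\end{equation}

The next lemma says that the anchor of a longest interval has only polynomially many possible locations. Here \emph{near} means within a fixed constant distance.

\begin{lemma}\label{L:anchor}
There is a set $A$ of $n^{O(1)}$ vertices within distance $O(n)$ of $o$, independent of the crossing, with the following property. Let $\theta\in\Lambda$ with $|\theta|\le1/4$, and let $I$ be a longest $\ell$-sealed interval containing $\theta$. If $\gamma o$ is near the point $z=(\theta,|I|)$, then $v(I)\in\gamma A$.
\end{lemma}

\begin{proof}
The \emph{frame} of an edge is the union of that edge and the four geodesic rays from its endpoints to the feet of their posts. By (H1), the line joining the feet of a wall is near the frame of its edge.

Let $e$ be the edge of a wall that seals $I$. Let $\xi=\max I$, and let $y$ be the height of the base of the corresponding post. Then $2|I|/L\le y\le2|I|$, so $e$ is within $O(n)$ of $z$. Moreover, $z$ is near the frame of $e$.

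Let $t=\tau(\xi)$, let $e'$ be the edge of the crossing from $v_{t-1}$ to $v_t=v(I)$, and let $I'=[\xi_{t-1},\xi_t]$. This interval contains $\xi$. If it also contains $\theta$, then it is $\ell$-sealed by \eqref{E:avoid}, so $|I'|\le|I|$. Otherwise $\theta<\xi_{t-1}\le\xi$. In both cases, $\xi_{t-1}$ is within $|I|$ of both $\theta$ and $\xi$. Thus the height $y'$ of $p_{t-1}$ is at most $2|I|$.

Because $|I'|\le Ly'$, the point $(\xi,y')$ is within $O(n)$ of $p_{t-1}$, and therefore of $v_t$. But $v_t$ is outside the horoballs of the wall that seals $I$, so
\[
-\ln y'=f_\xi(\xi,y')\le f_\xi(v_t)+O(n)\le-\ln y+O(n).
\]
Hence $y'\ge e^{-O(n)}|I|$, and $e'$ is also within $O(n)$ of $z$.

Let $y''$ be the height of $v_{t-1}$, and let $w=\min\{|I|,\max\{y'',|I'|\}\}$. The point $z'=(\xi,w)$ is within $O(n)$ of $z$. It is near the frame of $e$, because $w\le|I|$. It is near $(\xi_{t-1},w)$, because $\xi-\xi_{t-1}\le w$. The latter point is near the ray from $v_{t-1}$ to $\xi_{t-1}$ if $w\le y''$, and near the line from $\xi_{t-1}$ to $\xi_t$ if $w\le|I'|$. So $z'$ is also near the frame of $e'$.

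Truncate the rays of all frames at a suitable length $O(n)$. We have shown that the truncated frame of $e$ passes near $\gamma o$ and near the truncated frame of $e'$. There are $O(n^2)$ edges up to translation, so $O(n^3)$ truncated frames pass near any point, and $O(n^4)$ pass near any given truncated frame. This leaves $O(n^7)$ possibilities for $\gamma^{-1}e'$. Let $A$ be the set of their heads.
\end{proof}

\subsection{Doubling}

Root the Cayley tree of $F$ at its end $aaa\cdots$, which corresponds to the ideal point $\infty$. The point $w\infty$ corresponds to the end $waaa\cdots$. If a reduced word begins with $a^{-1}$, then its descendants are its reduced extensions. Let $y(w)$ be the height of $wo$. By (H1), the tree path from $\infty$ to any other $\theta\in\Lambda$ follows the vertical line over $\theta$ at bounded distance. This has two consequences.
\begin{itemize}
\item If $w'$ is a descendant of $w$, then $y(w')\asymp e^{-\dist(wo,w'o)}y(w)$. In particular, descending by $a^{\pm i}$ multiplies the height by $\lambda^{-i}$, up to a constant factor.
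\item If two finite points $\theta\ne\theta'$ of $\Lambda$ have lowest common ancestor $w$, then $|\theta-\theta'|\asymp y(w)$.
\end{itemize}

We use two integer parameters $k<h$. A \EMPH{stem} is a reduced word $W$ that begins with $a^{-h}b$ and ends with $b$ or $b^{-1}$. Every point of $\Lambda$ below a stem has absolute value $O(\lambda^{-h})\le1/4$. A stem is \EMPH{$\ell$-open} if
\[
s_\ell(W\infty)\le\lambda^{-k}y(W).
\]
Intuitively, one can descend the tree all the way to $Wa^k$ without crossing a sealed wall.

\begin{lemma}\label{L:double}
There are parameters $k<h=n^{O(1)}$, independent of the crossing, such that the following holds whenever $\ell+1$ is a level. If $W$ is an $\ell$-open stem, then there is an $(\ell+1)$-open stem $W'$ with $|W'|-h\ge2(|W|-h)$.
\end{lemma}

\begin{proof}
Let $i_0$ be a sufficiently large constant multiple of $n$, and let $r^*$ be a sufficiently large constant. For $i_0\le i\le k$, let $\theta_i=Wa^ib\,\infty$, and let $I_i$ be a longest $\ell$-sealed interval containing $\theta_i$.

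We have $|\theta_i-W\infty|\asymp\lambda^{-i}y(W)$. If $I_i$ contains $W\infty$, its length is at most $\lambda^{-k}y(W)$. Otherwise it has an endpoint between $\theta_i$ and $W\infty$, and \eqref{E:wall} applies. In either case,
\begin{equation}\label{E:small}
|I_i|=O(L\lambda^{-i}y(W)).
\end{equation}
Choose an integer $r_i$ with $|I_i|\asymp\lambda^{-i-r_i}y(W)$. Then $r_i\ge-O(n)$, so we may assume $r_i>-i_0$. Define
\[
x_i=\begin{cases}Wa^iba^{r_i}&\text{if }r_i\ge0,\\ Wa^{i+r_i}&\text{if }r_i<0.\end{cases}
\]
This tree vertex lies on the path to $\theta_i$ at height $\asymp|I_i|$. By Lemma \ref{L:anchor}, we have $x_i^{-1}v(I_i)\in A$.

\medskip\noindent\emph{Matching two anchors.}
The pair $\bigl(x_i^{-1}v(I_i),\ \min\{r_i,r^*\}\bigr)$ takes only $O(n|A|)$ values. We choose $k=n^{O(1)}$ large enough that two indices $i\ne j$ must give the same pair. Either $r_i=r_j$, or both numbers are at least $r^*$. In both cases, the element
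\[
g=x_jx_i^{-1}=Wa^jb\,a^{r_j-r_i}\,b^{-1}a^{-i}W^{-1}\in F
\]
satisfies $g\,v(I_i)=v(I_j)$ and $g\theta_i=\theta_j$. Let $u=g^{-1}\infty$ and $u'=g\infty$. The reduced word for $g^{-1}$ is $Wa^{i-j}W^{-1}$ if $r_i=r_j$, and $Wa^iba^{r_i-r_j}b^{-1}a^{-j}W^{-1}$ otherwise. Because $W^{-1}$ ends with $b^{-1}a^h$, this word has the form $W'a^h$, where $W'$ is a stem of length greater than $2|W|-h$. Moreover, $u=W'\infty$. We will show that $W'$ is $(\ell+1)$-open.

We first claim that
\begin{equation}\label{E:far}
|u-\theta_i|>|I_i|\qquad\text{and}\qquad|u'-\theta_j|>|I_j|.
\end{equation}
If $r_i=r_j$, the lowest common ancestor of $u$ and $\theta_i$ is $Wa^{\max\{i-j,0\}}$. Its height is $\Omega(\lambda^{i_0-i}y(W))$, so \eqref{E:small} gives the first inequality when $i_0$ is large. If $r_i\ne r_j$, the lowest common ancestor is $Wa^iba^{\max\{r_i-r_j,0\}}$. Its height is $\Omega(\lambda^{r^*}|I_i|)$, which gives the first inequality when $r^*$ is large. The second inequality is symmetric.

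As an orientation-preserving M\"obius transformation, $g$ has the form
\[
g(z)=u'-\frac{\kappa}{z-u}\qquad\text{for some }\kappa>0.
\]
Because $|u'|\le1/4$, evaluating $g^{-1}$ at $o$ gives $\kappa\asymp y(g^{-1})\asymp\lambda^{-h}y(W')$. We also have $(\theta_i-u)(u'-\theta_j)=\kappa>0$. Everything so far is symmetric in $i$ and $j$, and exchanging them replaces $g$ with $g^{-1}$. So we may assume the indices were named so that
\[
u<\theta_i\qquad\text{and}\qquad\theta_j<u'.
\]

\medskip\noindent\emph{Moving a wall.}
Let $J=[u-\alpha,\,u+\alpha']$ be any $(\ell+1)$-sealed interval containing $u$. It cannot contain $\theta_i$, because by \eqref{E:far} it would then be longer than $I_i$. Thus $\max J<\theta_i\le\max I_i$.

Suppose for a contradiction that $\alpha,\alpha'\ge4\kappa$. Apply $g$ to a wall that seals $J$. The result is a wall with interval
\[
J^*=[\,u'-\kappa/\alpha',\ u'+\kappa/\alpha\,]\subseteq[-1/2,1/2].
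\]
This interval contains $u'$. It also contains $\theta_j=u'-\kappa/(\theta_i-u)$, because $\theta_i-u>\alpha'$. By \eqref{E:far}, we have $|J^*|>|I_j|$ and $\max J^*>\max I_j$.

We show that $J^*$ is $\ell$-sealed, contradicting the choice of $I_j$. Take any walk from $v(J^*)$ of weight at most $2\ell c$. Prepend the part of the crossing from $v(I_j)$ to $v(J^*)$. Translate the result by $g^{-1}$, so that it starts at $v(I_i)$. Then prepend the part of the crossing from $v(J)$ to $v(I_i)$. Both parts run forward along the crossing, by the order of the right endpoints. We obtain a walk from $v(J)$ of weight at most $2(\ell+1)c$, which does not end in a horoball of the wall that seals $J$. Hence the original walk does not end in a horoball of the translated wall, as required.

We conclude that $J$ has an endpoint within $4\kappa$ of $u$. Because $u\in\Lambda$, inequality \eqref{E:wall} gives
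\[
|J|\le4L\kappa=O(L\lambda^{-h}y(W')).
\]
This is at most $\lambda^{-k}y(W')$ for a suitable $h=k+O(n)$.
\end{proof}

\begin{theorem}\label{Th:trapped}
There is a constant $C_1$ with the following property. For every strongly connected subgraph $H$ there is a set $Z_H$ of complexity $n^{O(1)}$ such that, for every $K\ge\log_2n$, the set $Z_H$ guards every walk in $\Lift H$ whose diameter is at most $2^K$ and whose weight $c$ satisfies
\[
C_1Kc+4\wt(H)<\mu(H).
\]
\end{theorem}

\begin{proof}
If the budget is not positive, let $Z_H=\{1\}$. Otherwise, the hypotheses pass to subwalks and translates, so it suffices to consider a walk $\omega$ whose geodesic passes through $1$. We must show that $\omega$ meets a fixed set of complexity $n^{O(1)}$.

Join each vertex of $\Lift H$ to the bases of its posts by geodesic segments. Fix a large constant $r$. Only $O(n^2)$ vertices have a segment that comes within $r$ of $o$, and they all lie within $O(n)$ of $o$. We put their positions into $Z_H$, and we assume that $\omega$ contains none of them.

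Lemma \ref{L:box} gives an element $g\in T$ and a subwalk of $g\omega$ that traverses a box of height $O(e^{-r})$. The segments at its vertices stay at distance at least $r$ from $go$. By (H2) and \eqref{E:post}, the foot of any exterior post of one of these vertices is within Euclidean distance $O(e^{-r})$ of that vertex. So Lemma \ref{L:exterior} turns the subwalk into a crossing. (If it runs from right to left, we reflect the coordinate $x$, which affects none of the arguments above.) If $C_1$ is large, then all integers from $0$ to $K+O(1)$ are levels.

Suppose the stem $W_0=a^{-h}b$ is $0$-open. Lemma \ref{L:double} gives, for each level $\ell$, an $\ell$-open stem $W$ of length at least $2^\ell$. Then $s_\ell(W\infty)\le y(W)=O(e^{-\Omega(2^\ell)})$. On the other hand, all bases of the crossing are within $O(2^K+n)=O(2^K)$ of $o$, so \eqref{E:lower} gives $s_\ell(W\infty)\ge e^{-O(2^K)}$. These bounds are incompatible for some $\ell=K+O(1)$.

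So $W_0$ is not $0$-open. Let $I$ be a longest $0$-sealed interval containing $\theta=W_0\infty$. Because $\lambda^{-k}y(W_0)<|I|\le1$, the point $(\theta,|I|)$ is near $\gamma o$ for some prefix $\gamma$ of $a^{-h}ba^k$. By Lemma \ref{L:anchor}, the walk $\omega$ has a vertex in $g^{-1}\gamma A$. We add the positions of all these vertices to $Z_H$, for all $g\in T$ and all prefixes $\gamma$.
\end{proof}

\section{Shortest Walks}\label{S:shortest}

We now remove the restriction on weights, for shortest walks. Our intermediate bounds depend polynomially on the \emph{logarithm} of the diameter, which is weak enough for Corollary \ref{C:diam} to bound the diameter itself.

\subsection{Clusters and Hubs}

Let $G_{\le w}$ be the subgraph of $G$ consisting of the edges of weight at most $w$. A \EMPH{cluster} is a strong component, with at least one edge, of some $G_{\le w}$. Two clusters that share a state are nested. A cluster is determined by any one of its heaviest edges, so there are at most $m$ clusters. The \EMPH{price} of a cluster $H$ is
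\[
\beta(H)=\max\{\mu(H),\wt(H)\}.
\]
A walk in $\Lift G$ \EMPH{touches} a cluster if one of its vertices has a state in that cluster.

\begin{lemma}\label{L:cheap}
For each $K\ge\log_2n$, there is a set $X_K$ of complexity $(nK)^{O(1)}$ that guards every walk of diameter at most $2^K$ whose weight is at most the price of every cluster it touches.
\end{lemma}

\begin{proof}
Let $c>0$ be the weight of the walk, and let $w=c/(C_2Km)$ for a large constant $C_2$. The walk traverses edges heavier than $w$ only $O(Km)$ times. Each stretch without such edges passes between strong components of $G_{\le w}$ fewer than $n$ times. Make each of these exceptional traversals a separate piece. Every other nonempty piece lies in the lift of a cluster $H$ with $\wt(H)\le mw<c$, and therefore $\mu(H)=\beta(H)\ge c$.

With $O(K)$ further cuts, each of these other pieces has weight at most $2mw$. If $C_2$ is large, then $2C_1Kmw+4mw<c$, so Theorem \ref{Th:trapped} applies to them. By Lemma \ref{L:concat}, we can take $X_K=B(O(\log nK))\bigcup_HZ_H$, where the union is over all clusters.
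\end{proof}

A \EMPH{hub} is a cluster of finite price that shares no state with a cluster of smaller price.

\begin{corollary}\label{C:hub}
Suppose a walk of weight $c$ and diameter at most $2^K$ is not guarded by $X_K$. Then it touches a cluster $H_1$ of price less than $c$, and $H_1$ contains a hub of price less than $c$.
\end{corollary}

\begin{proof}
Let $H_1$ be a cheapest cluster that the walk touches. Its price is less than $c$ by Lemma \ref{L:cheap}. Let $H$ be a cheapest cluster contained in $H_1$. A cluster that shares a state with $H$ either lies in $H_1$, or contains $H_1$ and is touched by the walk. In both cases its price is at least $\beta(H)$.
\end{proof}

Inside a hub, we can steer cheaply into a small target set.

\begin{lemma}\label{L:steer}
There is a number $k_0=n^{O(1)}$ such that for every integer $k\ge k_0$ there is a set $Y_k\subset\Gamma$ of size $k^{O(1)}$, within hyperbolic distance $k$ of $o$, with the following property. For every hub $H$ and every vertex $v$ of $\Lift H$ with $\dist(v,o)\le4k$, some walk in $\Lift H$ of weight at most $4k\beta(H)$ leads from $v$ to a position in $Y_k$.
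\end{lemma}

\begin{proof}
A \emph{step} toward $\xi$ is a minimum-weight walk in the lift of a hub $H$ that starts at a given vertex and advances toward $\xi$. Steps exist and have weight at most $\beta(H)$, so there are finitely many up to translation. Let $R$ be their largest diameter, and let $K=\log_2(n+R)$. By Lemma \ref{L:cheap} and the definition of a hub, $X_K$ guards every step.

Consider a step toward $\xi$, and normalize $f_\xi$ to vanish at its start. Then $f_\xi>1$ at its end, and by minimality $f_\xi\le O(1)$ at all its vertices. If its endpoints are at distance $r$, then $f_\xi\ge r/2-O(1)$ at the midpoint of the geodesic between them, as one sees by putting $\xi=\infty$. The step passes within $(nK)^{O(1)}$ of that midpoint, so $r\le(nK)^{O(1)}$. A step is a shortest walk in $\Lift H$, so Corollary \ref{C:diam} gives $R\le(nK)^{O(1)}$. It follows that $K=O(\log n)$, and $X_K$ has complexity $n^{O(1)}$.

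Now let $\xi$ be the endpoint of a ray from $v$ through $o$, and concatenate $4k$ steps toward $\xi$, starting at $v$. The last vertex lies in the horoball $\{f_\xi>f_\xi(o)\}$. By (H2), the geodesic from $v$ to that vertex passes within $O(1)$ of $o$. By Lemma \ref{L:concat}, the concatenation meets $Y_k=B(O(\log k))X_K$. This set has the required size and radius once $k$ exceeds a suitable polynomial in $n$.
\end{proof}

\subsection{Shortcuts}

\begin{lemma}\label{L:shortcut}
For $K\ge\log_2n$, every shortest walk $\omega$ in $\Lift G$ of diameter at most $2^K$ has a guard of complexity $(nK)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\rho$ be the smallest integer such that $B(\rho)$ guards $\omega$. Let $M=(n+\rho)^{C_3}$ for a large integer constant $C_3$, and let $r$ be a large constant multiple of $\log M$. We claim that $B(r)X_K$ guards $\omega$. This claim implies $\rho\le O(\log(n+\rho))+(nK)^{O(1)}$. Hence $\rho$, $M$, and the size of $B(r)$ are all $(nK)^{O(1)}$, and the lemma follows.

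Suppose the claim is false. After translating, some subwalk $\omega'$ has a geodesic through $1$ but does not meet $B(r)X_K$. In particular it avoids $B(r)$. By (H2), it sweeps an angle $\Omega(1)$ around $o$, and each of its edges subtends an angle much smaller than $1/M$. Choose $M$ sectors within this angle, with widths and gaps $\Omega(1/M)$. The walk $\omega'$ contains $M$ subwalks, in order, such that the $j$th stays in the $j$th sector and its endpoints subtend an angle $\Omega(1/M)$. The geodesic between those endpoints passes within $O(\log M)$ of $o$, so the $j$th subwalk contains a vertex within $O(\rho+\log M)$ of $o$.

At least $M/n$ of these vertices have the same state $q$. Call them $v_1,\dots,v_{M'}$, in order. Any two subtend an angle $\Omega(1/M)$ at $o$, so the geodesic between them passes within $O(\log M)$ of $o$. Because $\omega'$ avoids $B(r)X_K$, the subwalk between them is not guarded by $X_K$.

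Let $c>0$ be the smallest weight of a subwalk from some $v_j$ to $v_{j+1}$. This subwalk projects to a closed walk through $q$ in $G$. Apply Corollary \ref{C:hub} to it, obtaining a cluster $H_1$ and a hub $H$, both of price less than $c$. The union of the closed walk and $H_1$ is strongly connected and has total weight at most $2c$. So there are simple paths of weight at most $2c$, in both directions, between $q$ and every state of $H$.

Choose an integer $k\ge k_0$ with $k=k_0+O(n+\rho+\log M)$, large enough that every $v_j$ is within $k$ of $o$ and every walk with at most $n$ edges moves a distance at most $k$. From $v_j$, follow a simple path into $H$, and then apply Lemma \ref{L:steer}. We obtain a walk $\pi_j$ of weight $O(kc)$ from $v_j$ to a vertex $z_j$ of $\Lift H$ with position in $Y_k$.

We can also return cheaply from $z_j$ to $v_j$. Start at $z_j$ and repeat the following round: take a simple path to the state $q$, follow a translate of $\pi_j$, and steer back into $Y_k$. Before steering we are within $k+k+2k$ of $o$, so Lemma \ref{L:steer} applies, and each round has weight $O(kc)$. Within $n|Y_k|$ rounds, some vertex repeats between rounds. Thus $\Lift G$ has a closed walk of weight $k^{O(1)}c$ that contains a translate of $\pi_j$. Translating the rest of this closed walk shows that $d(z_j,v_j)\le k^{O(1)}c$.

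Some vertex equals $z_j$ for at least $M'/(n|Y_k|)$ indices. Let $i$ and $j$ be the first and last of these indices. Because $\omega$ is a shortest walk,
\[
(j-i)\,c\le d(v_i,v_j)\le d(v_i,z_i)+d(z_j,v_j)\le k^{O(1)}c.
\]
Therefore $M\le k^{O(1)}\le(n+\rho+\log M)^{O(1)}$, with constants independent of $C_3$. This is false when $C_3$ is large.
\end{proof}

\begin{corollary}\label{C:short}
A shortest walk whose endpoints are at distance at most $r\ge2$ has diameter $(n+r)^{O(1)}$ and is guarded by a ball of radius $(n+\log r)^{O(1)}$.
\end{corollary}

\begin{proof}
Let $R$ be its diameter, and let $K=\log_2(n+R)$. Lemma \ref{L:shortcut} and Corollary \ref{C:diam} give $R\le(nK+r)^{O(1)}$. Hence $K=O(\log(n+r))$, and both statements follow.
\end{proof}

\begin{theorem}\label{Th:structure}
There is a polynomial $R(n)$ such that, for every labeled graph $G$ with $n$ states and positive weights, $U_{R(n)}$ guards every shortest walk in $\Lift G$.
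\end{theorem}

\begin{proof}
Subwalks of shortest walks are shortest. So let $\omega$ be a shortest walk, let $\gamma_0,\dots,\gamma_d$ be a Cayley geodesic between its endpoints, and fix $i$. We show that $\omega$ meets $\gamma_iU_{R(n)}$. All distances in this proof are word distances.

For $r$ a power of two, say that a subwalk has \emph{scale $r$} if it satisfies two conditions. If $i-r>0$, it starts within $r/10$ of $\gamma_{i-r}$, and otherwise it starts where $\omega$ starts. If $i+r<d$, it ends within $r/10$ of $\gamma_{i+r}$, and otherwise it ends where $\omega$ ends. The whole walk has scale $r$ for all $r\ge d$.

Suppose some subwalk has scale $r$, where $r$ exceeds a suitable polynomial in $n$. Its endpoints are at distance at most $3r$, so by Corollary \ref{C:short} it is guarded by $B(r/20-2\delta)$. Because quadrilaterals are $2\delta$-thin, its geodesic passes within $2\delta$ of every $\gamma_j$ with $|j-i|\le r/2$. If $i+r/2<d$, we can therefore stop the subwalk at a vertex within $r/20$ of $\gamma_{i+r/2}$. If $i-r/2>0$, the geodesic of what remains still passes within $2\delta$ of $\gamma_{i-r/2}$, so we can trim the beginning in the same way. The result has scale $r/2$.

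By repeated halving, we obtain a subwalk whose endpoints are at distance $n^{O(1)}$ and whose geodesic passes within $2\delta$ of $\gamma_i$. Its diameter is $n^{O(1)}$ by Corollary \ref{C:short}. Lemma \ref{L:universal} completes the proof, after we increase the constant $C$ in the definition of $U_R$ by $2\delta$.
\end{proof}

\section{Algorithms}\label{S:algo}

From now on, weights are non-negative. Call a walk in $\Lift G$ \EMPH{optimal} if it is shortest and, subject to that, has the fewest edges. Only finitely many weights of walks lie below any bound, so an optimal walk remains shortest when we add a sufficiently small $\varepsilon>0$ to every edge weight. Thus Theorem \ref{Th:structure} applies to all optimal walks.

Our algorithms only add and compare weights, and for integer weights all intermediate values have polynomially many bits. They return each walk as a \emph{straight-line program}, which is a list of walks, each either a single edge or the concatenation of two earlier entries.

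\subsection{Walks with a Given Label}

\begin{theorem}\label{Th:label}
Given a labeled graph, states $s$ and $t$, and a word $\eta$, we can compute in polynomial time a minimum-weight walk from $s$ to $t$ whose label equals $\eta$ in $\Gamma$, or determine that none exists.
\end{theorem}

\begin{proof}
If $s=t$ and $\eta=1$, return the empty walk. Otherwise, compute the set $\Sigma$ of Lemma \ref{L:parse} for $Z=U_{R(n)}$. We then solve a context-free shortest path problem \cite{bjm} as follows. Maintain a table with an entry $\Delta(p,\zeta,q)$ for all states $p,q$ and all $\zeta\in\Sigma$. Initially, each entry is the weight of the edge from $p$ to $q$ with label $\zeta$, or $\infty$ if there is none. In each round, using the values from the previous round, perform all updates
\[
\Delta(p,\zeta\zeta',q')\leftarrow\min\bigl\{\Delta(p,\zeta\zeta',q'),\ \Delta(p,\zeta,q)+\Delta(q,\zeta',q')\bigr\}
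\]
for which $\zeta$, $\zeta'$, and $\zeta\zeta'$ lie in $\Sigma$.

Every finite entry is the weight of an actual walk with the indicated endpoints and label. An optimal walk from $(1,s)$ to $(\eta,t)$ has a $\Sigma$-parse, whose depth is at most $n^2|\Sigma|$ by the proof of Corollary \ref{C:diam}. So $\Delta(s,\eta,t)$ is correct after that many rounds. The successful updates form the straight-line program.
\end{proof}

\subsection{Graphs Drawn on Surfaces}

We represent a compact surface $S$ by a triangulation. A \EMPH{drawing} of a directed graph on $S$ sends its vertices to vertices of the triangulation, and its edges to explicitly listed walks in the triangulation. Input curves are represented in the same way. No injectivity is required, and the weights of the directed edges are unrelated to their drawings.

\begin{theorem}\label{Th:main}
Given a compact orientable surface $S$ and a non-negatively weighted directed graph drawn on $S$, we can compute each of the following in polynomial time, or determine that it does not exist:
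\begin{itemize}
\item[(a)] a shortest walk between two given vertices that is homotopic to a given path;
\item[(b)] a shortest nonempty contractible closed walk;
\item[(c)] a shortest closed walk freely homotopic to a given non-contractible closed curve.
\end{itemize}
Statements (a) and (b) also hold for non-orientable surfaces.
\end{theorem}

\begin{proof}
Problem (b) reduces to (a) by trying each edge as the first edge of the walk. For non-orientable surfaces, (a) reduces to the same problem in the orientable double cover. So assume that $S$ is orientable. After contracting a spanning tree of the triangulation, every edge of the directed graph has a label in $\pi_1(S)$, and the input curve becomes an element $\eta$.

Suppose $S$ is not the torus. We embed $\pi_1(S)$ as a subgroup $\Pi$ of $\Gamma$. If $\pi_1(S)$ is free, we send its $i$th generator to $a_1^ia_2a_1^{-i}$. If $S$ is closed with genus $g\ge2$, then $S$ is homeomorphic to the cyclic cover of the genus-$2$ surface defined by the exponent sum of $a_1$ modulo $g-1$. Computing canonical systems of loops \cite{lpvv} on $S$ and on this cover makes the embedding explicit in polynomial time. In both cases, all labels have polynomial length. Membership in $\Pi$ is also easy to test, either by retracting to $F_1$ or by computing an exponent sum. After subdividing edges so that all labels lie in $B(1)$, Theorem \ref{Th:label} solves (a).

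For (c), take a solution with the fewest edges in the subdivided graph. It lifts to a bi-infinite walk invariant under $\eta$, in which the original vertices have positions in $\Pi$. A period of this walk, from an original vertex $(\gamma,q)$ to $(\eta\gamma,q)$, is optimal. By (H3), its geodesic passes near the axis of $\eta$. After translating by a power of $\eta$, it passes near $\Pre(\eta)$. By Theorem \ref{Th:structure}, the lift meets $\Pre(\eta)B(O(1))U_{R(n)}$. Hence it has an original vertex with position in
\[
\Pi\cap\Pre(\eta)\,B(O(1))\,U_{R(n)}\,P^{-1},
\]
where $P$ is the set of prefixes of the original edge labels. For every $\gamma$ in this set and every original state $q$, we use Theorem \ref{Th:label} to find a shortest closed walk at $q$ with label $\gamma^{-1}\eta\gamma$. We return the best one.

Finally, suppose $S$ is the torus. After subdivision there are $n$ states, and each label is zero or a unit vector in $\mathbb Z^2$. Problem (c) reduces to (a) by trying each starting state. Consider a solution to (a) with the fewest edges. Mark the first visit to each state, and repeatedly remove simple cycles from the stretches into which the marks divide the walk. What remains has at most $n^2$ edges and visits the same states, so any subcollection of the removed cycles can be reinserted. Hence no nonempty subcollection has total label zero.

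Each cycle label has $\ell_1$-norm at most $n$, and we can add at most $n^2+|\eta|$ unit vectors to make the total zero. The Steinitz lemma \cite{gs} states that vectors in the plane with norm at most $n$ and sum zero can be ordered so that every partial sum has norm at most $2n$. Between any two equal partial sums there must be an added vector. So there are only $O(n^2(n^2+|\eta|))$ cycles. The walk therefore has polynomially many edges, and Dijkstra's algorithm finds it in a polynomial portion of the lift.
\end{proof}

\subsection{Rational Subsets}

\begin{corollary}
The rational subset and submonoid membership problems for fundamental groups of compact surfaces are solvable in polynomial time, even when the surface is part of the input. For every fixed closed orientable surface of genus at least $2$, both problems are P-complete.
\end{corollary}

\begin{proof}
The upper bounds are special cases of Theorem \ref{Th:main}(a). Subgroup membership in free groups is P-complete under logspace reductions \cite{am}. It is a special case of submonoid membership, and each of these surface groups contains a free group of rank $2$.
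\end{proof}

Theorem \ref{Th:structure} also gives a weighted, polynomial-size analogue of Benois's construction \cite{benois}. Here a walk \emph{spells} the word obtained by listing its edge labels and deleting the identities.

\begin{theorem}\label{Th:benois}
Given a labeled graph $G$, we can construct in polynomial time a labeled graph $G'$, whose states include those of $G$, with the following property. For all states $s,t$ of $G$ and every geodesic word $\eta$, the minimum weight of a walk in $G'$ from $s$ to $t$ that spells $\eta$ equals the minimum weight of a walk in $G$ from $s$ to $t$ whose label equals $\eta$ in $\Gamma$.
\end{theorem}

\begin{proof}
Let $Z=U_{R(n)}$. The states of $G'$ are the pairs $(\zeta,q)$ with $\zeta\in Z'$, where we identify $q$ with $(1,q)$. For each $x\in B(1)$, we add an edge from $(\zeta,q)$ to $(\zeta',q')$ with label $x$ and weight $d\bigl((\zeta,q),(x\zeta',q')\bigr)$, whenever this weight is finite. Theorem \ref{Th:label} computes these weights.

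Every walk in $G'$ from $s$ to $t$ expands to a walk in $G$ with the same label and weight. Conversely, apply Lemma \ref{L:track} to an optimal walk from $(1,s)$ to $(\eta,t)$ and to the geodesic spelled by $\eta$. The resulting pieces define a walk in $G'$ of no greater weight that spells $\eta$.
\end{proof}

\begin{corollary}
For every fixed closed orientable surface of genus at least $2$, inclusion and equality of rational subsets of its fundamental group are PSPACE-complete.
\end{corollary}

\begin{proof}
Embed the group in $\Gamma$. Theorem \ref{Th:benois}, followed by intersection with the regular language of geodesic words, gives a nondeterministic automaton of polynomial size for the geodesic words that represent elements of a given rational subset. Inclusion and equality for nondeterministic automata are in PSPACE. They are PSPACE-hard over a two-letter alphabet \cite{meyer}, and the group contains a free monoid of rank $2$.
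\end{proof}

We do not know the smallest possible size of a guard in Theorem \ref{Th:structure}. A bound that is nearly linear in $n$ would be a natural first step toward algorithms with small exponents.

\begin{thebibliography}{99}\small

\bibitem{abdfr} L. Asencio-Mart\'in, J. R. Britnell, A. Duncan, D. Francoeur, and S. Rees. Stallings foldings for rational subsets of automatic groups. arXiv:2607.26284, 2026.

\bibitem{am} J. Avenhaus and K. Madlener. The Nielsen reduction and P-complete problems in free groups. \emph{Theoret. Comput. Sci.} 32, 1984.

\bibitem{bjm} C. Barrett, R. Jacob, and M. Marathe. Formal-language-constrained path problems. \emph{SIAM J. Comput.} 30, 2000.

\bibitem{benois} M. Benois. Parties rationnelles du groupe libre. \emph{C. R. Acad. Sci. Paris S\'er. A} 269, 1969.

\bibitem{bh} M. R. Bridson and A. Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

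\bibitem{ccl} S. Cabello, \'E. Colin de Verdi\`ere, and F. Lazarus. Finding shortest non-trivial cycles in directed graphs on surfaces. \emph{J. Comput. Geom.} 7, 2016.

\bibitem{ce} \'E. Colin de Verdi\`ere and J. Erickson. Tightening nonsimple paths and cycles on surfaces. \emph{SIAM J. Comput.} 39, 2010.

\bibitem{wp} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson, and W. P. Thurston. \emph{Word Processing in Groups}. Jones and Bartlett, 1992.

\bibitem{ew} J. Erickson and Y. Wang. Topologically trivial closed walks in directed surface graphs. arXiv:1812.01564, 2018.

\bibitem{fg} I. Foniqi and R. D. Gray. Magnus submonoids and membership problems in one-relator, surface and hyperbolic groups. arXiv:2509.24480, 2025.

\bibitem{fgn} I. Foniqi, R. D. Gray, and C.-F. Nyberg-Brodda. Membership problems for positive one-relator groups and one-relation monoids. arXiv:2305.15672, 2023.

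\bibitem{fox} K. Fox. Shortest non-trivial cycles in directed and undirected surface graphs. \emph{Proc. SODA}, 2013.

\bibitem{gs} V. S. Grinberg and S. V. Sevast'yanov. Value of the Steinitz constant. \emph{Funct. Anal. Appl.} 14, 1980.

\bibitem{hs} J. Hass and P. Scott. Intersections of curves on surfaces. \emph{Israel J. Math.} 51, 1985.

\bibitem{js} M. Jacques and I. Short. Semigroups of isometries of the hyperbolic plane. arXiv:1609.00576, 2016.

\bibitem{katok} S. Katok. \emph{Fuchsian Groups}. University of Chicago Press, 1992.

\bibitem{lpvv} F. Lazarus, M. Pocchiola, G. Vegter, and A. Verroust. Computing a canonical polygonal schema of an orientable triangulated surface. \emph{Proc. SoCG}, 2001.

\bibitem{lohrey} M. Lohrey. The rational subset membership problem for groups: A survey. In \emph{Groups St Andrews 2013}. Cambridge University Press, 2015.

\bibitem{meyer} A. R. Meyer and L. J. Stockmeyer. The equivalence problem for regular expressions with squaring requires exponential space. \emph{Proc. 13th Symp. Switching and Automata Theory}, 1972.

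\bibitem{ms} D. E. Muller and P. E. Schupp. Groups, the theory of ends, and context-free languages. \emph{J. Comput. System Sci.} 26, 1983.

\bibitem{mnu} A. Myasnikov, A. Nikolaev, and A. Ushakov. Knapsack problems in groups. \emph{Math. Comp.} 84, 2015.

\bibitem{rips} E. Rips. Subgroups of small cancellation groups. \emph{Bull. London Math. Soc.} 14, 1982.

\end{thebibliography}

\end{document}
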